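# The difference formula and one half of the non-degeneracy conjecture for p-adic heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adachi, Katagiri and Shii computed the difference of the two Frobenius $p$-adic heights of a two-dimensional Galois representation, and deduced under further hypotheses that one of them is non-zero. We extend their formula to all dimensions and all splittings, and determine how the radical of the height depends on the splitting. For Mordell–Weil groups we prove that the part of the radical that no splitting can remove has at most half the total dimension. For an elliptic curve over $\mathbb Q$ of rank $r$, every cyclotomic $p$-adic height therefore has rank at least $r/2-1$. In particular, if $r\ge3$, the canonical height is non-trivial at every good ordinary prime.

## 1. Introduction

Fix a prime $p$, put $C=\overline{\mathbb Q}_p$, and fix $\overline{\mathbb Q}\subset C$. Galois representations are defined over finite extensions of $\mathbb Q_p$, and we extend scalars to $C$. Throughout, $F$ is a number field.

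### Previous results

The canonical cyclotomic $p$-adic height is conjectured to be non-degenerate (Schneider [Sc]). The known general results give only non-triviality, that is, rank at least one.

- Bertrand [Be1] treated CM elliptic curves over $\mathbb Q$ at ordinary primes. Burungale–Disegni [BD] treated families of CM abelian varieties.
- For elliptic curves at supersingular primes, see Kobayashi [Ko] and Burungale–Kobayashi–Ota [BKO].
- For ordinary weight-two forms of analytic rank one, Büyükboduk–Pollack–Sasaki [BPS] showed that one of the two heights is non-trivial.
- Adachi–Katagiri–Shii [AKS] proved the difference formula for two-dimensional symplectic self-dual representations. Over $\mathbb Q$ they deduce that one of the two heights is non-trivial if the Frobenius eigenvalues are distinct and localization at $p$ is non-zero. For non-torsion points in weight two, the last condition holds by Burungale–Skinner–Wan [BSW].

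As [AKS] point out, non-triviality of the canonical height has remained open for elliptic curves over $\mathbb Q$ at good ordinary primes. I know of no earlier general lower bound for the rank of a $p$-adic height that grows with the Mordell–Weil rank.

### The difference formula and the radical

Let $V$ be a $p$-adic representation of $G_F$ satisfying (Hyp 1)–(Hyp 3) of [AKS]. Thus $V$ is unramified almost everywhere and semistable above $p$, and the local Euler polynomials of $V$ and $V^*(1)$ do not vanish at $1$. Put
$$D=\bigoplus_{v\mid p}D_{\rm dR}(V_v)=\bigoplus_{\tau:F\to C}D_\tau,\qquad D^+=\mathrm{Fil}^0D .$$
Let $\log:H^1_f(F,V)\to D/D^+$ be localization at $p$ followed by the Bloch–Kato logarithm, and similarly for $V^*(1)$. A *splitting* is an $F\otimes C$-linear section $N:D/D^+\to D$, which we identify with its image.

For a continuous $\ell:\mathbb A_F^\times/F^\times\to\mathbb Q_p$, let $h_N$ be Nekovář's height, and put
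$$B(\xi',\xi)=\sum_{v\mid p}\ell_v\bigl(\exp\,[\xi'_v,\xi_v]_{\rm dR}\bigr).$$
The cyclotomic $\ell$ has $\ell_v=-\log_p\circ \mathrm{Norm}$ for $v\mid p$. In that case $B=-\sum_\tau[\ ,\ ]_\tau$.

**Theorem A.**

(i) *For all splittings $N,N'$, and all $a'\in H^1_f(F,V^*(1))$ and $a\in H^1_f(F,V)$,*
$$h_N(a',a)-h_{N'}(a',a)=B\bigl(\log a',(N-N')\log a\bigr).$$

(ii) *Let $V$ be symplectic self-dual, and let $X\subset H^1_f(F,V)$ be a subspace. Put $\mathrm{rad}_N=\{a\in X:h_N(X,a)=0\}$. Then $R_X=\mathrm{rad}_N\cap\ker\log$ is independent of $N$. There is a $B$-isotropic subspace $\mathcal H\subset D$ such that, for every $N$,*
$$\mathrm{rad}_N/R_X\cong N\cap\mathcal H .$$

(iii) *Suppose also that $\ell$ is cyclotomic and that each $D_\tau$ has a symplectic basis $(\mathbf e_{\tau,i},\mathbf f_{\tau,i})_i$ of Frobenius eigenvectors. Suppose that every choice of one vector from each pair spans a splitting. Then $\mathrm{rad}_N=R_X$ for at least one of these splittings.*

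Part (i) contains the main theorem of [AKS] and is proved by their method. In dimension two, the hypothesis of (iii) is their (Hyp 4) together with distinctness of the eigenvalues. Part (iii) then gives a non-trivial Frobenius height over any $F$ whenever $\log|_X\neq0$. Because the eigenline may vary with $\tau$, their conditions on the primes above $p$ and on the Witt index are not needed.

### The main result

No change of splitting affects $R_X$, so bounding it requires arithmetic input.

Let $A/F$ be an abelian variety with arbitrary reduction, and let $\ell$ be cyclotomic. For $y\in A^\vee(F)$, let $G_y$ be the corresponding extension of $A$ by $\mathbb G_m$. A *cyclotomic height* is a bilinear map $h:A^\vee(F)\times A(F)\to C$ which, up to a fixed non-zero factor, has the form
$$h(y,x)=\sum_{v\nmid\infty}\psi_{y,v}(\tilde x).\tag{1}$$
Here $\tilde x\in G_y(F)$ lifts $x$, and $\psi_{y,v}:G_y(F_v)\to C$ is a continuous homomorphism extending $\ell_v$. This covers the heights of Schneider, Mazur–Tate and Zarhin [Sc, MT, Za], and Nekovář's heights on Mordell–Weil classes (§4). Put
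$$M(A)=A(F)\otimes C,\qquad R(A)=\{x\in M(A):\ \log_Ax=0,\ h(A^\vee(F),x)=0\},$$
where $\log_A:M(A)\to\operatorname{Lie}A\otimes_{\mathbb Q}C$ collects the logarithms at all $v\mid p$.

**Theorem B.**

(i) *The space $R(A)$ is independent of $h$ and stable under $\operatorname{End}_F(A)$. For every idempotent $e\in\operatorname{End}_F(A)\otimes C$,*
$$\dim eR(A)\le\tfrac12\dim eM(A).$$
*In particular, every cyclotomic height has rank at least $\frac12\operatorname{rank}A(F)-[F:\mathbb Q]\dim A$.*

(ii) *Suppose that $A$ is semistable above $p$ and that $V=e(V_pA\otimes C)$ is symplectic self-dual. Put $X=eM(A)$. Then $\dim R_X\le\frac12\dim X$. Hence, in the situation of Theorem A(iii), one of the Frobenius heights has rank at least $\frac12\dim X$ on $X$.*

**Theorem C.** *Let $E/\mathbb Q$ be an elliptic curve of rank $r$, and let $p$ be any prime.*

(i) *Every cyclotomic height on $E(\mathbb Q)$ has rank at least $r/2-1$, so it is non-trivial if $r\ge3$. If $r\ge4$, no rational point of infinite order is orthogonal to all of $E(\mathbb Q)$.*

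(ii) *If $p$ is good, then $h_N$ has rank at least $r/2$ for all splittings $N$ but at most one. If $p$ is supersingular, both Frobenius heights have rank at least $r/2$.*

(iii) *If $p$ is multiplicative, the height defined by the Mazur–Tate sigma function has rank at least $(r-1)/2$, so it is non-trivial if $r\ge2$.*

At a non-split prime, the height in (iii) is the one in the $p$-adic BSD conjecture of [MTT]. Section 5 also gives the analogue of (ii) for weight-two newforms, at each prime of the Hecke field above $p$.

We do not prove full non-degeneracy. Non-triviality of the canonical height for non-CM curves of rank one or two at good ordinary primes remains open.

The proof uses Bloch's extension of $A$ by the torus dual to $A^\vee(\mathbb Q)$ [Bl]. Bertrand [Be2] has used such extensions to study orthogonality for heights. We identify $R(A)$ with the kernel of the $p$-adic logarithm of this extension, and bound that kernel by a sharpening of a theorem of Waldschmidt.

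## 2. Proof of Theorem A

We recall the definition of $h_N$ from [Ne] and [AKS, §2]. Let
$$0\to C(1)\to\mathcal E\to V\to0$$
be the extension such that $\mathcal E^*(1)$ has class $a'$. A mixed extension gives a lift $\tilde a\in H^1(F,\mathcal E)$ of $a$, and
$$h_N(a',a)=-\sum_{v\nmid\infty}\ell_v(w_v\tilde a_v).\tag{2}$$
For $v\nmid p$, the map $w_v$ inverts the isomorphism $H^1(F_v,C(1))\to H^1(F_v,\mathcal E)$.

For $v\mid p$, let $x^\varphi\in D_{\rm cris}(\mathcal E^*(1)_v)^{\varphi=1}$ be the unique lift of $1$. Let $s_v:D_{\rm dR}(V_v)\to D_{\rm dR}(\mathcal E_v)$ be the section whose image is annihilated by $x^\varphi$. Then
$$w_v\tilde a_v=\tilde a_v-\exp_{\mathcal E}(s_vN_v\log a_v)\in H^1(F_v,C(1)).$$
We use two standard facts.

- If $x\in D^+_{\rm dR}(\mathcal E^*(1)_v)$ lifts $1$, then $x-x^\varphi$ represents $\log a'_v$ ([Ne, Lemma 2.7], [AKS, §3.1]).
- If $V$ is symplectic self-dual and $N$ is Lagrangian, then $h_N$ is symmetric ([Ne, §4.11 and §7]).

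**(i)** Put $\omega_v=(N_v-N'_v)\log a_v\in D_{\rm dR}^+(V_v)$. Modulo $D^+_{\rm dR}(\mathcal E_v)$, the element $s_v\omega_v$ equals some $c_v\in D_{\rm dR}(C(1))$. By (2), the difference of the heights is $\sum_{v\mid p}\ell_v(\exp c_v)$. Since $x$ annihilates $D^+_{\rm dR}(\mathcal E_v)$,
$$c_v=[x,s_v\omega_v]=[x-x^\varphi,s_v\omega_v]=[\log a_v',\omega_v].$$
This proves (i).

To recover the formula of [AKS], use their notation and write $\log a_v=\lambda\,\phi\omega$ and $\log a'_v=\lambda'\phi\omega$. Since $(N_\alpha-N_\beta)\phi\omega=(\alpha-\beta)\omega$, we get
$$c_v=(\alpha-\beta)\lambda\lambda'[\phi\omega,\omega]=(\alpha-\beta)\,\frac{\log(a'_v)(\omega)\,\log(a_v)(\omega)}{[\phi\omega,\omega]}.$$

**(ii)** By (i), $R_X$ is independent of $N$. Let $\mathcal K$ be the space of pairs $(a,\xi)\in X\times D$ such that $\xi$ lifts $\log a$ and
$$h_N(a',a)+B(\log a',\xi-N\log a)=0\quad\text{for all }a'\in X.$$
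Again by (i), $\mathcal K$ is independent of $N$. Let $\mathcal H$ be its projection to $D$.

An element $a$ lies in $\mathrm{rad}_N$ exactly when $(a,N\log a)\in\mathcal K$. If $(a,\xi)\in\mathcal K$ and $\xi\in N$, then $\xi=N\log a$. Hence $a\mapsto N\log a$ maps $\mathrm{rad}_N$ onto $N\cap\mathcal H$, with kernel $R_X$.

To prove isotropy, take $N$ Lagrangian. For $(a,\xi),(a',\xi')\in\mathcal K$, write $\xi=N\log a+\omega$ and $\xi'=N\log a'+\omega'$. Both $N$ and $D^+$ are isotropic, so
$$B(\xi,\xi')=B(\log a,\omega')-B(\log a',\omega)=-h_N(a,a')+h_N(a',a)=0.$$

**(iii)** This is Arnold's lemma on coordinate Lagrangians. Index the pairs by a single set, and let $U$ be the Lagrangian spanned by all the $\mathbf e_i$. Choose $I$ with
$$U=(U\cap\mathcal H)\oplus\langle\mathbf e_i:i\in I\rangle,$$
and let $N$ be spanned by the $\mathbf e_i$ with $i\in I$ and the $\mathbf f_j$ with $j\notin I$.

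An element $\xi\in N\cap\mathcal H$ is orthogonal to both summands of $U$. Since $B$ is non-degenerate, $\xi\in U$. Thus $\xi\in(U\cap\mathcal H)\cap\langle\mathbf e_i:i\in I\rangle=0$. Now apply (ii). ∎

## 3. Logarithms on semiabelian varieties

**Theorem D.** *Let $G/\overline{\mathbb Q}$ be an extension of an abelian variety of dimension $g$ by a torus of dimension $t$. Let $\Gamma\subset G(\overline{\mathbb Q})$ be a finitely generated subgroup of rank $r\ge1$ with compact closure in $G(C)$. Suppose that its image in $G/H$ has rank $r$ for every connected algebraic subgroup $H\ne G$.*

*Let $W\subset\operatorname{Lie}G$ be a $\overline{\mathbb Q}$-subspace, and let $n$ be the dimension of the span of $\log_G\Gamma$ in $(\operatorname{Lie}G/W)\otimes C$. Then*
$$n\ge\frac{r\operatorname{codim}W}{r+t+2g}.$$

In Waldschmidt's bound ([Wa1]; see the final remarks of [Wa2]), only direct factors $\mathbb G_m$ have weight $1$ in the denominator. For Bloch's extension that denominator is $r+2t+2g$, which in §4 would give asymptotically one third instead of one half. We obtain weight $1$ for the whole torus by interpolating at division points. The proof uses Laurent's interpolation determinants and the following special case of [Ph, Théorème 2.1].

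**Philippon's zero estimate.** *Let $G\subset\mathbb P^\nu$ be a connected commutative algebraic group of dimension $d$ in characteristic zero. There is $c_0\ge1$ with the following property. Let $\Sigma\subset G$ be finite and contain $0$. Suppose that a form of degree $T\ge1$, not identically zero on $G$, vanishes to order greater than $dT$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\neq G$ with*
$$\#\bigl((\Sigma+H)/H\bigr)\le c_0\,T^{\operatorname{codim}(W+\operatorname{Lie}H)}.$$

*Proof of Theorem D.*

**Step 1. Reduction.** For a quotient $G'=G/H$, with $H\ne G$ connected, let $t'$ and $g'$ be its toric and abelian dimensions. Put
$$\theta(G')=\frac{\operatorname{codim}(W+\operatorname{Lie}H)}{r+t'+2g'}.$$
This takes finitely many values. Passing to a quotient preserves the hypotheses and does not increase $n$. We may therefore assume that $\theta=\theta(G)$ is the maximum value.

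Put $d=t+g$, $b=t+2g$ and $w=\dim W$. Suppose, for a contradiction, that $n<r\theta$. Since $(r+b)\theta=d-w$, this says
$$b\theta+w+n<d.\tag{3}$$

**Step 2. Heights and coordinates.** Let $\overline G$ be Serre's compactification [Se]. It is a $(\mathbb P^1)^t$-bundle over the abelian quotient, and $G$ acts on it. Embed it in $\mathbb P^\nu$ by a very ample positive combination of the boundary divisor and the pull-back of a symmetric ample divisor. Arrange that the origin is $(1:0:\dots:0)$.

The Weil height on $G(\overline{\mathbb Q})$ is then $h_1+h_2+O(1)$. Here $h_2$ is the pull-back of a Néron–Tate height, and the canonical boundary height $h_1\geq 0$ satisfies
$$h_1(kz)=|k|h_1(z),\qquad h_1(z+z')\le h_1(z)+h_1(z').\tag{4}$$
See [Vo, §2] or [Kü]. Indeed, $h_1$ is a weighted sum, over all places, of the absolute values of the real-valued homomorphisms extending $\log|x_i|$ from the torus. The function $\sqrt{h_2}$ also satisfies (4).

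Choose linear coordinates $u=(u_1,\dots,u_d)$ on $\operatorname{Lie}G$ such that $W=\{u_{w+1}=\dots=u_d=0\}$. Let $\mathbf x(u)=(1,x_1(u),\dots,x_\nu(u))$ be the power series representing $\exp u$.

Near $\overline G\times\{0\}$, the action $\overline G\times G\to\overline G$ is described by finitely many tuples $\mathbf A$ of bihomogeneous forms. Each tuple represents the action wherever it is non-zero. We may take them all of one bidegree $(c,c)$, with algebraic integer coefficients. Let $K$ be a number field over which all these data and the points of $\Gamma$ are defined. Let $v$ be the place given by $K\subset C$, and write $\|\cdot\|$ for the maximum norm.

The forms $\mathbf A(\cdot,\mathbf x(0))$ have no common zero on $\overline G$. By the Nullstellensatz, there is $0<\epsilon\le1$ such that
$$\max_{\mathbf A}\|\mathbf A(\mathbf z,\mathbf x(0))\|\ge\epsilon$$
whenever $\|\mathbf z\|=1$ and $\mathbf z$ represents a point of $\overline G(C)$. Rescale $u$ by a power of $p$ so that all non-constant coefficients of $\mathbf x(u)$ have absolute value less than $\epsilon$, and so that $\exp$ is a homomorphism on the open unit polydisc, inverse to $\log$.

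Given $\zeta\in G(C)$, choose $\mathbf z$ and $\mathbf A$ as in the last inequality. Divide $\mathbf A(\mathbf z,\mathbf x(u))$ by a component with largest constant term. This gives
$$\Psi_\zeta(u)\in\mathcal O_C[[u]]^{\nu+1},$$
which represents $\zeta+\exp u$ and has one component equal to $1$.

Finally, replace $\Gamma$ by a free subgroup of finite index with a basis $\gamma_1,\dots,\gamma_r$ in $\exp(p\mathcal O_v^d)$.

**Step 3. A non-zero determinant.** Let $T$ be a large integer. All implied constants below are independent of $T$. Choose $k$ prime to $p$ with $c_0T^\theta<k\le c_0T^\theta+2$. Define the following subsets of $G(\overline{\mathbb Q})$, where the $a_j$ are integers:
$$\Sigma=\Bigl\{z:kz=\sum a_j\gamma_j,\ 0\le a_j<k\Bigr\},\qquad \Omega=\Bigl\{z:kz=\sum a_j\gamma_j,\ 0\le a_j\le dk\Bigr\}.$$
The set $\Omega$ contains all sums of $d$ elements of $\Sigma$ and is stable under $\operatorname{Gal}(\overline{\mathbb Q}/K)$. By (4), its points have Weil height $O(1)$.

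For $G'=G/H$ as in Step 1, the map $G[k]\to G'[k]$ is onto because $H$ is divisible. The $k^r$ points $\sum a_j\gamma_j$ with $0\le a_j<k$ remain distinct in $G'$. So the image of $\Sigma$ in $G'$ has at least
$$k^{r+t'+2g'}>c_0T^{\operatorname{codim}(W+\operatorname{Lie}H)}$$
elements, by the maximality of $\theta$. By the zero estimate, a form of degree $T$ that vanishes to order greater than $dT$ along $W$ on $\Omega$ vanishes on $G$.

Put $L=\binom{T+d}{d}$, and choose monomials $P_1,\dots,P_L$ of degree $T$ that are linearly independent on $G$. For each $z\in\Omega$, choose algebraic coordinates $\mathbf z$ and a tuple $\mathbf A$ with $\mathbf A(\mathbf z,\mathbf x(0))\ne0$. Put $\Phi_z(u)=\mathbf A(\mathbf z,\mathbf x(u))$. By the previous paragraph, there are points $z_i\in\Omega$ and multi-indices $\tau_i\in\mathbb N^w$ with $|\tau_i|\le dT$ such that
$$\Delta=\det\Bigl(\partial^{\tau_i}\bigl[P_j(\Phi_{z_i}(u))\bigr]_{u=0}\Bigr)_{1\le i,j\le L}\ne0.$$
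Let $K'/K$ be a finite extension containing the coordinates $\mathbf z_i$. Then $\Delta\in K'$. We normalize absolute values to extend those of $\mathbb Q$.

**Step 4. A bound at every place.** For each place $\mathfrak v$ of $K'$,
$$\log|\Delta|_{\mathfrak v}\le cT\sum_i\log\|\mathbf z_i\|_{\mathfrak v}+c_{\mathfrak v}LT\log T,\tag{5}$$
where $c_{\mathfrak v}\ge0$ depends only on the place of $K$ below $\mathfrak v$ and is zero for almost all of them.

To see this, include the affine coordinates $x_j$ in a finite generating set of the ring of an affine neighbourhood of $0$ in $G$. The invariant derivations $\partial/\partial u_i$ send the generators to fixed polynomials in the generators. Measure a polynomial by the sum of the absolute values of its coefficients at infinite places, and by their maximum at finite places.

The polynomial $P_j(\mathbf A(\mathbf z_i,\mathbf x))$ has degree at most $cT$ in $\mathbf x$. Its norm is at most $\|\mathbf z_i\|^{cT}$, times $e^{O(T)}$ at infinite places. Each of the at most $dT$ derivations raises the degree by $O(1)$. It multiplies the norm by $O(T)$ at infinite places, and by at most a constant, almost always $1$, at finite places. Evaluating at $0$ and using $\log L!=O(L\log T)$ gives (5).

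**Step 5. A better bound above $v$.** Let $\mathfrak v\mid v$, and view $K'$ in $C$ through a $K$-embedding inducing $\mathfrak v$. Let $\mathcal V$ be the $K_v$-span of $W$ and $\log\Gamma$. It has dimension $w+n$. Let $s=(s_1,\dots,s_{w+n})$ be the coordinates on $\mathcal V$ given by a basis of $\mathcal V\cap\mathcal O_v^d$.

Since $\Omega$ is Galois stable and $p\nmid k$, we have
$$z_i=\zeta_i+\exp y_i,\qquad \zeta_i\in G[k],\qquad y_i=k^{-1}\log(kz_i)\in\mathcal V\cap p\mathcal O_v^d.$$
Therefore $\Phi_{z_i}(u)=\mu_i(u)\Psi_{\zeta_i}(y_i+u)$, where $\mu_i$ is a component of $\Phi_{z_i}$. In particular, the coefficients of $\mu_i$ are bounded by $\|\mathbf z_i\|^c$.

For $\zeta\in G[k]$, expand
$$P_j(\Psi_\zeta)|_{\mathcal V}=\sum_{\kappa\in\mathbb N^{w+n}}f_{\zeta,\kappa,j}\,s^\kappa,\qquad |f_{\zeta,\kappa,j}|\le1.$$
Row $i$ of the matrix defining $\Delta$ is then $\sum_\kappa\beta_{i,\kappa}\,(f_{\zeta_i,\kappa,j})_j$, where, with $u$ restricted to $W$,
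$$\beta_{i,\kappa}=\partial^{\tau_i}\bigl[\mu_i(u)^T s(y_i+u)^\kappa\bigr]_{u=0}.$$
The coordinates $s(y_i)$ are divisible by $p$, and $s|_W$ has integral coefficients in $u_1,\dots,u_w$. Hence
$$|\beta_{i,\kappa}|\le\|\mathbf z_i\|^{cT}|p|^{|\kappa|-dT}.$$

Expand $\Delta$ by multilinearity. A term indexed by $(\kappa_1,\dots,\kappa_L)$ vanishes unless the pairs $(\zeta_i,\kappa_i)$ are distinct. There are $k^b=O(T^{b\theta})$ possible values of $\zeta$. By (3), there is $\eta>0$ such that, for large $T$, at most $L/2$ pairs $(\zeta,\kappa)$ have $|\kappa|<T^{1+\eta}$. Every non-zero term therefore has $\sum_i|\kappa_i|\ge LT^{1+\eta}/2$, and
$$\log|\Delta|_{\mathfrak v}\le cT\sum_i\log\|\mathbf z_i\|_{\mathfrak v}-L\bigl(\tfrac12T^{1+\eta}-dT\bigr)\log p.\tag{6}$$

**Step 6. The product formula.** Sum (6) over $\mathfrak v\mid v$ and (5) over the other places, with weights $[K'_{\mathfrak v}:\mathbb Q_{\mathfrak v}]/[K':\mathbb Q]$. The places above $v$ have total weight $\delta=[K_v:\mathbb Q_p]/[K:\mathbb Q]$, which is independent of $T$. Since the $z_i$ have bounded height,
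$$0\le O(LT\log T)-\tfrac12\delta LT^{1+\eta}\log p.$$
This is false for large $T$. ∎

## 4. Proof of Theorem B

Let $G/F$ be an extension of $A$ by a split torus $S$. Write $G(F)^b$ for the group of points that lie in a compact subgroup of $G(F_v)$ for every finite $v$.

**Lemma.** *The map $G(F)^b\otimes\mathbb Q\to A(F)\otimes\mathbb Q$ is surjective. If $F=\mathbb Q$, it is bijective and $G(\mathbb Q)^b$ is finitely generated.*

*Proof.* By Hilbert 90, a point of $A(F)$ lifts to some $z\in G(F)$. Spreading out shows that $z$ lies in a compact subgroup at almost all $v$.

At each remaining $v$, choose a compact open subgroup $U_v\subset G(F_v)$. Its image in the compact group $A(F_v)$ is open, hence of finite index. After replacing $z$ by a multiple, we thus have $z\in s_vU_v$ with $s_v\in S(F_v)$. Multiply further by the class number. Then some $s\in S(F)$ has the same valuations as $s_v$ at these places and is a unit elsewhere, so $s^{-1}z\in G(F)^b$.

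The kernel of $G(F)^b\to A(F)$ is $S(\mathcal O_F)$, which is finite for $F=\mathbb Q$. ∎

**The height on the kernel of the logarithm.** Let $x\in M(A)$ satisfy $\log_Ax=0$, and lift it to $\tilde x\in G_y(F)^b\otimes C$. Then $\log_{G_y}\tilde x$ lies in $\operatorname{Lie}\mathbb G_m\otimes_{\mathbb Q}C=F\otimes C$.

For $v\nmid p$, the map $\psi_{y,v}$ kills compact subgroups, since these are virtually pro-$q$ for a prime $q\neq p$. For $v\mid p$, its restriction to a compact subgroup is a $\mathbb Q_p$-linear function of the logarithm. That linear function equals $-\operatorname{Tr}$ on $\operatorname{Lie}\mathbb G_m$. So (1) becomes
$$h(y,x)=-\operatorname{Tr}_{F/\mathbb Q}\log_{G_y}\tilde x.\tag{7}$$
This has three consequences.

1. The space $R(A)$ is independent of $h$.
2. For a homomorphism $\phi:A\to A'$ we have $\phi R(A)\subset R(A')$, because $G_{\phi^\vee y'}=\phi^*G_{y'}$.
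3. For $A_1=\operatorname{Res}_{F/\mathbb Q}A$ we have $R(A)=R(A_1)$. Indeed, the canonical isomorphism $A^\vee(F)\cong A_1^\vee(\mathbb Q)$ sends $G_y$ to the push-out of $\operatorname{Res}_{F/\mathbb Q}G_y$ along the norm. Compact subgroups map to compact subgroups, and the derivative of the norm is the trace.

**Reduction to the simple case.** By consequence 3, we may take $F=\mathbb Q$. The algebra $\operatorname{End}(A)\otimes C$ is a product of matrix algebras. For a module $Y$ over $\mathrm{Mat}_m(C)$, we have $\dim eY=(\operatorname{rank}e)(\dim Y)/m$. It therefore suffices to prove (i) for primitive central idempotents.

By consequence 2, $R$ is compatible with products and isogenies. So we may assume that $A$ is simple over $\mathbb Q$ and that $e$ is a primitive idempotent of $Z\otimes\overline{\mathbb Q}$, where the number field $Z$ is the centre of $\operatorname{End}(A)\otimes\mathbb Q$. Put $g=\dim A$ and $r=\operatorname{rank}A(\mathbb Q)$. We may assume $r>0$.

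**Bloch's extension.** Choose $m\ge1$ such that $Y=mA^\vee(\mathbb Q)$ is torsion-free. It has rank $r$. Let $G$ be the extension of $A$ by the split torus with character group $Y$, whose push-out along $y\in Y$ is $G_y$. Since $Y$ is stable under dual endomorphisms, $\operatorname{End}(A)$ acts on $G$. It preserves $\Gamma=G(\mathbb Q)^b$. By the Lemma and (7),
$$\Gamma\otimes C=M(A),\qquad R(A)=\ker\bigl(\log_G:\Gamma\otimes C\to\operatorname{Lie}G\otimes C\bigr).$$

We check the hypothesis of Theorem D. A character of $G_{\overline{\mathbb Q}}$ restricts on the torus to some $y\in Y$ for which $G_y$ splits. Thus $y=0$, and the character is trivial. So no non-zero quotient of $G_{\overline{\mathbb Q}}$ is a torus, and each such quotient maps onto a non-zero quotient of $A_{\overline{\mathbb Q}}$. Since $A$ is simple over $\mathbb Q$, every non-torsion point of $A(\mathbb Q)$ generates a Zariski-dense subgroup. Hence $\Gamma$ has rank $r$ in every non-zero quotient of $G_{\overline{\mathbb Q}}$.

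Take $W=(1-e)\operatorname{Lie}G_{\overline{\mathbb Q}}$. Both $\operatorname{Lie}G$ and $A(\mathbb Q)\otimes\mathbb Q$ are vector spaces over $Z$, so
$$\operatorname{codim}W=\frac{r+g}{[Z:\mathbb Q]},\qquad\dim eM(A)=\frac r{[Z:\mathbb Q]}.$$
The map $\log_G$ commutes with $e$. Theorem D with $t=r$ now gives
$$\dim eM(A)-\dim eR(A)\ \ge\ \frac{r}{2r+2g}\cdot\frac{r+g}{[Z:\mathbb Q]}\ =\ \tfrac12\dim eM(A).$$
This proves the inequality in (i) for all $A/F$ and all $e$. The last assertion of (i) follows because $R(A)$ is the kernel of $\log_A$ on the radical of $h$, and the target of $\log_A$ has dimension $[F:\mathbb Q]\dim A$.

**Part (ii).** If $A$ is semistable above $p$, then $V_pA$ satisfies (Hyp 1)–(Hyp 3). By Cartier duality, the extension $\mathcal E$ attached to the Kummer class of $y$ is $V_pG_y$, up to a universal sign. In (2) we may take for $\tilde a$ the Kummer class of $\tilde x$. Then (2) has the form (1), with $\psi_{y,v}=\ell_v\circ w_v\circ\mathrm{Kummer}$. So Nekovář's heights restrict to cyclotomic heights on Mordell–Weil classes.

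By Faltings' theorem $\operatorname{Hom}_F(A,A')\otimes\mathbb Q_p=\operatorname{Hom}_{G_F}(V_pA,V_pA')$, the self-duality of $V$ and its inverse come from $C$-linear combinations of homomorphisms between $A$ and $A^\vee$. The self-duality therefore identifies $X=eM(A)$ with $e^\vee M(A^\vee)$.

Extend a splitting for $V$ by any splitting for $(1-e)(V_pA\otimes C)$. The resulting height is the orthogonal sum of the heights of the two summands. Hence $R_X=X\cap R(A)=eR(A)$. Now apply (i) and Theorem A(iii). ∎

## 5. Proof of Theorem C

**(i)** The rank bound is Theorem B(i).

Let $y$ have infinite order, and let $r'\ge1$ be the rank of $\{x\in E(\mathbb Q):h(y,x)=0\}$. Let $\Gamma$ be the preimage of this group in $G_y(\mathbb Q)^b$. By (1), $\log\Gamma$ lies in the kernel of the non-zero linear form defined by $\psi_{y,p}$. The hypothesis of Theorem D holds as in §4. With $t=g=1$ and $W=0$, it gives $1\ge2r'/(r'+3)$. Thus $r'\le3$.

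**(ii)** More generally, let $f$ be a weight-two newform with trivial character and level prime to $p$. Let $K_f$ be its Hecke field, $A_f$ its abelian variety, and $\mathfrak p\mid p$ a prime of $K_f$. Put $r=\dim_{K_f}A_f(\mathbb Q)\otimes\mathbb Q$. Take $V=V_{\mathfrak p}A_f$ and its Mordell–Weil subspace $X$, which has dimension $r$.

Here $\dim D=2$, so $\dim\mathcal H\le1$. By construction, $\mathcal H$ is defined over $K_{f,\mathfrak p}$. Theorems A(ii) and B(ii) give
$$\operatorname{rank}(h_N|_X)\ge r/2-\dim(N\cap\mathcal H).$$
So every $h_N$ has rank at least $r/2-1$. The rank is at least $r/2$ except possibly for one splitting, which is defined over $K_{f,\mathfrak p}$.

For a supersingular elliptic curve, $T^2-a_pT+p$ is Eisenstein. Neither Frobenius eigenline is then defined over $\mathbb Q_p$, so neither is the exception.

**(iii)** We use a direct determinant argument.

Take a minimal Weierstrass equation, with $x$ translated by an integer so that $x\ge1$ on $E(\mathbb R)\setminus\{0\}$. For $P\ne0$, write $x(P)=a(P)/d(P)^2$ in lowest terms. Then
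$$\log a(P)=Q(P)+O(1),\tag{8}$$
where $Q$ is the suitably normalized, positive definite Néron–Tate form.

Over the unramified quadratic extension $K$ of $\mathbb Q_p$, the curve is a Tate curve $\mathbb G_m/q^{\mathbb Z}$. Let $u_P$ be the unit parameter of a point $P$ in the formal group. Up to normalization, the quadratic form of the sigma height is given on a free subgroup $\Gamma\subset E(\mathbb Q)$ of finite index by
$$Q_p(P)=\log_p\frac{\sigma^2(u_P)}{d(P)^2},\qquad \sigma^2(u)=c_E\frac{(u-1)^2}{u}\prod_{j\ge1}\frac{(1-q^ju)^2(1-q^j/u)^2}{(1-q^j)^4}.$$
Here $c_E$ and $\sigma^2(u_P)/d(P)^2$ are units of $K$; see [MTT, Ch. II] and [SW, §4].

Let $\rho$ be the rank of this height. There are linear forms $\xi_s,\eta_s$ with
$$Q_p(P+P')=Q_p(P)+Q_p(P')+\sum_{s=1}^\rho\xi_s(P)\eta_s(P').$$
Shrink $\Gamma$ so that $Q_p$, $\xi_s$ and $\eta_s$ take values in $p^2\mathbb Z_p$. Let $c$ be the number of roots of unity in $K$, and put $f(u)=(\sigma^2(u)x(u))^c$. Then
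$$a(P)^c=f(u_P)\exp(-cQ_p(P)).\tag{9}$$

The function $f=\sum_{\nu\in\mathbb Z}b_\nu u^\nu$ is holomorphic on $\mathbb G_m$ and satisfies $f(qu)=q^{-c}u^{-2c}f(u)$. Hence $b_{\nu+2c}=q^{\nu+c}b_\nu$, and
$$\operatorname{ord}_pb_\nu\ge\frac{\operatorname{ord}_pq}{4c}\,\nu^2-O(1).\tag{10}$$

Assume $r\ge1$. Let $P_1,\dots,P_L$ be the $L=S^r$ points with coordinates in $\{1,\dots,S\}$ in a basis of $\Gamma$. Put
$$\Delta=\det\bigl(a(P_i+P_j)^c\bigr)\in\mathbb Z.$$

*The determinant is non-zero.* By (8) and the parallelogram law,
$$a(P_i+P_j)^c\,e^{-2cQ(P_i)-2cQ(P_j)}$$
lies between $\Lambda^{-1}e^{-cQ(P_i-P_j)}$ and $\Lambda e^{-cQ(P_i-P_j)}$, with $\Lambda$ independent of $\Gamma$ and $S$. Replace $\Gamma$, once and for all, by a multiple for which
$$\sum_{0\ne P\in\Gamma}e^{-cQ(P)}<\Lambda^{-2}.$$
The rescaled matrix is then strictly diagonally dominant, so $\Delta\ne0$. By (8),
$$\operatorname{ord}_p\Delta\le\log|\Delta|/\log p=O(LS^2).\tag{11}$$

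*The determinant is highly divisible by $p$.* By (9), after scaling rows and columns by units, the $(i,j)$ entry is
$$\sum_{\nu\in\mathbb Z,\ \kappa\in\mathbb N^\rho}\frac{b_\nu(-c)^{|\kappa|}}{\kappa!}\;u_{P_i}^\nu\,\xi(P_i)^\kappa\cdot u_{P_j}^\nu\,\eta(P_j)^\kappa.$$
This expresses the matrix as a sum of matrices of rank at most one. By (10), the entries of the summand $(\nu,\kappa)$ have valuation at least $c_1(\nu^2+|\kappa|)-c_2$, with $c_1>0$.

In the expansion of the determinant, only terms with $L$ distinct pairs $(\nu,\kappa)$ survive. There are $O(R^{\rho+1/2})$ pairs with $\nu^2+|\kappa|\le R$. Thus, for some $c_3>0$ and all large $S$,
$$\operatorname{ord}_p\Delta\ge c_3L\cdot L^{2/(2\rho+1)}-c_2L.$$
Comparing with (11) as $S\to\infty$ gives $r\le2\rho+1$. ∎

## References

[AKS] T. Adachi, Y. Katagiri, R. Shii, *A difference formula of p-adic height pairings via the Bloch–Kato logarithm map*, arXiv:2609.35626.

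[Be1] D. Bertrand, *Valeurs de fonctions thêta et hauteurs p-adiques*, Progr. Math. 22 (1982).

[Be2] D. Bertrand, *Transcendence problems related to heights*, lecture at the Fields Institute, 2017, and the references there.

[Bl] S. Bloch, *A note on height pairings, Tamagawa numbers, and the Birch and Swinnerton-Dyer conjecture*, Invent. Math. 58 (1980).

[BD] A. Burungale, D. Disegni, *On the non-vanishing of p-adic heights on CM abelian varieties, and the arithmetic of Katz p-adic L-functions*, Ann. Inst. Fourier 70 (2020).

[BKO] A. Burungale, S. Kobayashi, K. Ota, *p-adic L-functions and rational points on CM elliptic curves at inert primes*, J. Inst. Math. Jussieu 23 (2024).

[BSW] A. Burungale, C. Skinner, X. Wan, *A refined non-vanishing of the p-adic logarithm of a rational point on an abelian variety*, arXiv:2603.20886.

[BPS] K. Büyükboduk, R. Pollack, S. Sasaki, *p-adic Gross–Zagier formula at critical slope and a conjecture of Perrin-Riou*, preprint.

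[Ko] S. Kobayashi, *The p-adic Gross–Zagier formula for elliptic curves at supersingular primes*, Invent. Math. 191 (2013).

[Kü] L. Kühne, *The bounded height conjecture for semiabelian varieties*, Compos. Math. 156 (2020).

[MT] B. Mazur, J. Tate, *Canonical height pairings via biextensions*, Progr. Math. 35 (1983).

[MTT] B. Mazur, J. Tate, J. Teitelbaum, *On p-adic analogues of the conjectures of Birch and Swinnerton-Dyer*, Invent. Math. 84 (1986).

[Ne] J. Nekovář, *On p-adic height pairings*, Progr. Math. 108 (1993).

[Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986); errata, 115 (1987).

[Sc] P. Schneider, *p-adic height pairings I, II*, Invent. Math. 69 (1982) and 79 (1985).

[Se] J.-P. Serre, *Quelques propriétés des groupes algébriques commutatifs*, Astérisque 69–70 (1979).

[SW] W. Stein, C. Wuthrich, *Algorithms for the arithmetic of elliptic curves using Iwasawa theory*, Math. Comp. 82 (2013).

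[Vo] P. Vojta, *Integral points on subvarieties of semiabelian varieties, I*, Invent. Math. 126 (1996).

[Wa1] M. Waldschmidt, *Dépendance de logarithmes dans les groupes algébriques*, Progr. Math. 31 (1983).

[Wa2] M. Waldschmidt, *On the p-adic closure of a subgroup of rational points on an Abelian variety*, arXiv:1012.4823.

[Za] Yu. Zarhin, *p-adic heights on abelian varieties*, Progr. Math. 81 (1990).
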